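\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmint}{Theorem}
\newtheorem{conjintro}[thmint]{Conjecture}
\newtheorem{propintro}[thmint]{Proposition}
\newtheorem*{remark*}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Generators of arithmetic hyperbolic lattices]{Generators of arithmetic hyperbolic lattices in large dimension and non-reflective roots}
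\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of generators of a cocompact arithmetic lattice of simplest type in $\Isom(\HH^n)$ tends to infinity with $n$, uniformly over all such lattices, congruence or not. In even dimensions this covers every cocompact arithmetic lattice, and the growth is at least linear. For congruence lattices, with or without cusps, the growth is already visible in the abelianization. The proof replaces the mirrors of Vinberg's theory by non-reflective hyperplanes, which Siegel's formula shows to be far apart on average.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a totally real number field of degree $d$ and discriminant $D$, with ring of integers $\OO$. Let $V$ be a quadratic space over $k$ of dimension $N=n+1$, which has signature $(n,1)$ at one real place and is positive definite at the others. Write $E=\R^{n,1}$ for the completion of $V$ at the first place. One sheet of the quadric $(x,x)=-1$ in $E$ is the hyperbolic space $\HH^n$. The automorphs of an $\OO$-lattice $L\subset V$ that preserve this sheet form a lattice $\Or^+(L)$ in $\Isom(\HH^n)$.

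A lattice $\Gamma$ commensurable with $\Or^+(L)$ is said to be \emph{of simplest type}. For $n\geq4$ it is cocompact exactly when $d\geq2$. Up to conjugacy, an arithmetic lattice in $\Isom(\HH^n)$ is of simplest type whenever $n$ is even or the lattice has cusps \cite{VS}. We call $\Gamma$ \emph{rational} if it lies in $\Or(V)$, and \emph{congruence} if it contains a principal congruence subgroup of $\Or^+(L)$.

The problem treated here is whether the rank $\rk\Gamma$, the least number of generators, can stay bounded as $n\to\infty$. For example, is there in every dimension a closed arithmetic hyperbolic manifold whose fundamental group has two generators? A two-generator subgroup is easily made Zariski dense, so the question is whether all subgroups with few generators are \emph{thin}, that is, of infinite index.

In higher real rank the dimension is no obstacle. Non-uniform arithmetic groups have finite index subgroups with three generators \cite{SV}, and for $\mathrm{SL}_n(\Z)$ two suffice \cite{Me}. In the hyperbolic setting the results we know concern a fixed dimension. Biringer and Souto \cite{BS} showed that closed arithmetic $3$-manifolds with bounded rank and injectivity radius bounded below lie in finitely many commensurability classes. Zevenbergen \cite{Ze} recently removed the second hypothesis. In any dimension a large injectivity radius forces a large rank \cite{De,KW}, but an arithmetic lattice may contain Zariski dense subgroups generated by short elements. The arithmetic Margulis lemma \cite{FHR} excludes these only when $d$ is large in terms of $n$. Vinberg's theorem \cite{Vi} does hold for all large $n$, but it is about generation by reflections. We know of no earlier lower bound for the rank which grows with $n$ and is valid throughout a commensurability class. Our main result is such a bound.

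\begin{thmint}\label{thm1}
There are absolute constants $c>0$ and $n_0$ such that the following holds for every cocompact lattice $\Gamma$ of simplest type in $\Isom(\HH^n)$ with $n\geq n_0$.
\begin{itemize}
\item[(i)] If $\Gamma$ is rational, which is always the case for even $n$, then
$$\dim H^1(\Gamma,E)\geq(cn)^dD^{1/2}\quad\text{and}\quad \rk\Gamma\geq(cn)^{d-1}D^{1/2}.$$
\item[(ii)] In all cases $\rk\Gamma\geq\frac12\log_2\big((cn)^{d-1}D^{1/2}\big)$.
\end{itemize}
\end{thmint}

Since $d\geq2$, the rank tends to infinity with $n$. In particular, for large even $n$, every subgroup of a cocompact arithmetic lattice with fewer than $cn$ generators is thin. No congruence condition is imposed.

When there are cusps the second bound in (i) would be empty, and we argue modulo $2$ instead. Let $R(\Gamma)$ be the normal subgroup generated by the hyperbolic reflections in $\Gamma$.

\begin{thmint}\label{thm2}
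With $c$ and $n_0$ as above, let $\Gamma$ be a congruence lattice of simplest type, cocompact or not, and let $n\geq n_0$.
\begin{itemize}
\item[(i)] If $\Gamma$ is rational, then $\Gamma/R(\Gamma)$ maps onto $(\Z/2)^r$ with $r\geq(cn)^dD^{1/2}$.
\item[(ii)] In all cases $\dim H^1(\Gamma,\F_2)\geq\frac12\log_2\big((cn)^dD^{1/2}\big)$.
\end{itemize}
\end{thmint}

Thus $\Or^+(n,1;\Z)$ needs at least $cn$ generators in addition to all of its reflections. The theorem applies to every maximal lattice of simplest type, since these are congruence \cite{ABSW}.

\begin{remark*}
The space $H^1(\Gamma,E)$ consists of the infinitesimal deformations of $\Gamma$ in $\Or(n+1,1)$ \cite{JM}. So Theorem~\ref{thm1} also shows that, for large even $n$, no closed arithmetic hyperbolic $n$-manifold is infinitesimally conformally rigid.
\end{remark*}

Three classes of lattices are not covered: the non-arithmetic ones, the arithmetic ones in odd dimensions that come from quaternion algebras, and the non-congruence ones with cusps. We expect that they behave in the same way.

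\begin{conjintro}
The least rank of a lattice in $\Isom(\HH^n)$ tends to infinity with $n$.
\end{conjintro}

Our starting point is the certificate of Fuchs, Meiri and Sarnak \cite{FMS}. They prove that a subgroup is thin by showing that its image is small in a quotient of the ambient lattice. Their quotient is $\Gamma/R(\Gamma)$, which comes from the chambers cut out by the mirrors, and they control the image through a graph that joins root vectors at small distance. They remark that first cohomology could serve the same purpose, but that little is known about it for the full integral orthogonal group.

We produce such cohomology from chambers and roots as well. The roots are allowed to have norm as large as a small multiple of $n$. They no longer define reflections, but there are now about $n^d$ kinds of them. Their hyperplanes still cut $\HH^n$ into chambers, and recording the walls crossed on the way from a point to its translate gives a cocycle. To see that these cocycles are independent we need only know that two of the hyperplanes are seldom close together.

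\begin{propintro}\label{sparse}
There are absolute constants $c_0>0$ and $n_0$ such that, for $n\geq n_0$, every rational lattice $\Gamma$ of simplest type has $r\geq(c_0n)^dD^{1/2}$ distinct orbits of hyperplanes $\cH_1,\dots,\cH_r$ with the following properties.
\begin{itemize}
\item[(i)] Their union $\cH$ is locally finite, and each $H\in\cH$ has finite volume modulo its stabilizer $\Gamma_H$.
\item[(ii)] No member of $\cH$ is the mirror of a reflection in $\Gamma$.
\item[(iii)] For each $H\in\cH$, the points of $H$ at distance more than $4$ from all other members of $\cH$ make up at least half of the volume of $\Gamma_H\backslash H$.
\end{itemize}
\end{propintro}

The cocycles themselves are classical. They are Millson's hypersurface classes \cite{Mi}, taken modulo $2$, and the bending classes of Johnson and Millson \cite{JM}. Their relation to modular forms is developed in \cite{FM,BMM}, but we do not use it. Independence is usually obtained by passing to a cover in which the hypersurfaces are embedded. That would tell us nothing about $\Gamma$, and Proposition~\ref{sparse} takes the place of this step. The use of Siegel's formula to exclude short vectors goes back to Conway and Thompson \cite{MH}. Playing a test function against the spectral gap of a congruence group, as we do for Theorem~\ref{thm2}, is familiar from the finiteness theorems for reflection groups \cite{LMR,ABSW}.

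Section~\ref{prelim} contains preliminaries, Proposition~\ref{sparse} is proved in Section~\ref{roots}, and the theorems are deduced from it in Section~\ref{cross}.

\section{Lattices of simplest type: preliminaries}\label{prelim}

\subsection{Setup}
We assume throughout that $N\geq16$. The real places of $k$ are denoted by $\sigma$, and $\sigma_1$ is the one where $V$ is indefinite. Fractional ideals are viewed as lattices in $\R^d$, so that $\fa$ has covolume $D^{1/2}\Nm\fa$. The constants $C_1,C_2,C_3$ below are absolute.

\begin{lemma}\label{rational}
If $\Gamma$ is of simplest type, then $\Gamma_0=\Gamma\cap\Or(V)$ is normal in $\Gamma$, and $\Gamma/\Gamma_0$ is an elementary abelian $2$-group. If $n$ is even then $\Gamma=\Gamma_0$.
\end{lemma}

\begin{proof}
The commensurator of $\Or^+(L)$ acts by $k$-automorphisms on the adjoint group \cite{Bo}, and for $N>8$ these come from similitudes. So each $\gamma\in\Gamma$ has the form $\mu^{-1/2}g$, where $g\in\mathrm{GL}(V)$ multiplies the form by $\mu\in k^\times$. The map $\gamma\mapsto\mu$ is a homomorphism to $k^\times/k^{\times2}$ with kernel $\Gamma_0$. Since $\mu^N=(\det g)^2$, it is trivial when $N$ is odd.
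\end{proof}

\subsection{The invariant lattice}
The \emph{scale} of $L$ is the fractional ideal $\fs=(L,L)$, and $L^\#$ denotes the dual lattice.

\begin{lemma}\label{lattice}
A rational lattice $\Gamma$ preserves an $\OO$-lattice $L\subset V$ such that, for every prime $\fp$, the completion $L_\fp$ has an $\fs_\fp$-modular orthogonal summand of rank at least $N/2$.
\end{lemma}

\begin{proof}
The $\Gamma$-orbit of any $\OO$-lattice is finite, so there are invariant lattices, and hence invariant integral ones. Let $L'$ be maximal among the latter. If $L'_\fp$ had a Jordan component of scale $\fp^j$ with $j\geq2$, then
$$L'+(\fp^{-1}L'\cap\fp L'^\#)$$
would be a larger invariant integral lattice. Thus $L'_\fp$ is the sum of a unimodular and a $\fp$-modular lattice. At the finitely many primes where the second summand has rank more than $N/2$, replace $L'_\fp$ by its dual. There the scale becomes $\fp^{-1}$, and the large summand becomes $\fp^{-1}$-modular.
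\end{proof}

\subsection{Counting elements of an ideal}
We need a count that is uniform in the field.

\begin{lemma}\label{count}
There is $C_1\geq1$ such that, for every fractional ideal $\fa$ and every cube $Q\subset\R^d$ parallel to the axes with side $Z\geq C_1(D\Nm\fa)^{1/d}$,
$$C_1^{-d}\,\frac{Z^d}{D^{1/2}\Nm\fa}\leq|\fa\cap Q|\leq C_1^{d}\,\frac{Z^d}{D^{1/2}\Nm\fa}.$$
\end{lemma}

\begin{proof}
Fix a smooth compactly supported function $\phi\geq0$ on $\R$, not identically zero. Put $\langle t\rangle=\max(1,|t|)$, so that $|\hat\phi(t)|\leq A\langle t\rangle^{-4}$ for some $A$. By Poisson summation, for any $y\in\R^d$,
$$\sum_{\alpha\in\fa}\prod_\sigma\phi\Big(\frac{\sigma\alpha-y_\sigma}{Z}\Big)=\frac{Z^d}{D^{1/2}\Nm\fa}\big(\hat\phi(0)^d+\eta\big),\qquad
|\eta|\leq A^d\sum_{0\neq\xi\in\fa^*}\prod_\sigma\langle Z\sigma\xi\rangle^{-4},$$
where $\fa^*$ is the trace dual of $\fa$. A nonzero $\xi\in\fa^*$ has $|\Nm\xi|\geq(D\Nm\fa)^{-1}$, and therefore $\prod_\sigma|Z\sigma\xi|\geq C_1^d$. In particular each half-open unit cube contains at most one point of $Z\fa^*$. Summing over unit cubes gives $\sum_\xi\prod_\sigma\langle Z\sigma\xi\rangle^{-2}\leq6^d$. Hence
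$$|\eta|\leq(6A/C_1^2)^d\leq\tfrac12\hat\phi(0)^d$$
if $C_1$ is large. Apply this to one $\phi$ lying below the indicator function of $[0,1]$ and to one lying above it, and enlarge $C_1$.
\end{proof}

\section{Non-reflective roots}\label{roots}

In this section $\Gamma$ is rational and $L$, $\fs$ are given by Lemma~\ref{lattice}. For $v\in V$ with $\sigma_1(v,v)>0$ we write $H_v$ for the hyperplane $v^\perp\cap\HH^n$.

\subsection{The hyperplanes}\label{hyperplanes}
Let $0<\varepsilon\leq1$ be an absolute constant, to be fixed in Section~\ref{estimate}, and suppose that $\varepsilon N\geq2C_1$. Put
\begin{equation}\label{defY}
P=D\Nm\fs,\qquad Y=\varepsilon NP^{1/d},
\end{equation}
and let
$$\cM=\{m\in2\fs\mid Y\leq\sigma m\leq2Y\text{ for all }\sigma\}.$$
By Lemma~\ref{count}, $|\cM|\geq(\varepsilon N/2C_1)^dD^{1/2}$. By a \emph{root} we mean a vector $v\in L$ with $(v,v)\in\cM$ and $(v,L)=\fs$. The last condition implies that $L\cap kv=\OO v$.

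\begin{lemma}\label{exist}
Every $m\in\cM$ is the norm $(v,v)$ of a root.
\end{lemma}

\begin{proof}
A modular lattice of rank at least $5$ over $\OO_\fp$ splits off a hyperbolic plane \cite[92:1, 93:18]{OM}. So $L_\fp$ contains isotropic vectors $e,e'$ such that $\pi=(e,e')$ generates $\fs_\fp$. The vector $v_\fp=e+(m/2\pi)e'$ lies in $L_\fp$, has norm $m$, and satisfies $(v_\fp,L_\fp)=\fs_\fp$.

The space $V$ represents $m$ by the Hasse--Minkowski theorem. By strong approximation \cite[104:3]{OM} there is $v\in L$ of norm $m$ which is close to $v_\fp$ at the primes dividing $m\fs^{-1}$. At the other primes $(v,v)$ already generates $\fs_\fp$.
\end{proof}

If $v$ and $uv$ are both roots, then $u$ is a unit and $|\sigma u|\leq\sqrt2$ for all $\sigma$. A half-open unit cube contains at most one algebraic integer, so at most $3^d$ units satisfy these inequalities. Choose $m_1,\dots,m_r$ representing the classes of $\cM$ modulo squares of units. Then
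\begin{equation}\label{rbound}
r\geq3^{-d}|\cM|\geq(\varepsilon N/6C_1)^dD^{1/2}.
\end{equation}
Choose a root $v_j$ of norm $m_j$, and let $\cH_j$ be the $\Gamma$-orbit of $H_{v_j}$. These orbits are distinct.

Part (i) of Proposition~\ref{sparse} is now standard. The roots whose hyperplanes meet a given ball are bounded at every real place, so they are finite in number. The stabilizer of $H_v$ is an arithmetic lattice in the isometry group of $H_v$.

For part (ii), suppose that the reflection in a root $v$ of norm $m$ preserves $L$. Then $2(v,L)m^{-1}v\subset L$, so $2\fs\subset m\OO$. This is impossible, because $\Nm m\geq Y^d\geq2^dD\Nm\fs$ with $\varepsilon N>2$ makes $\Nm m>\Nm(2\fs)$. (We may assume $C_1>1$.) It remains to prove (iii).

\subsection{Siegel's formula}
Let $U$ be a quadratic space over $k$ of dimension at least $5$ which is indefinite at $\sigma_1$. Give each real completion $U_\sigma$ the Lebesgue measure determined by a basis with Gram matrix $\mathrm{diag}(\pm1)$. Let $\Lambda\subset U$ be an $\OO$-lattice, $\Lambda'\subset U$ a coset of $\Lambda$, and $B=\prod_\sigma B_\sigma$ a product of compact sets $B_\sigma\subset U_\sigma$.

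For $t\in k$, let $\delta_\sigma(t)$ be the measure of $\{w\in B_\sigma\mid w\neq0,\ (w,w)=\sigma t\}$ with respect to the quotient measure $dw/d(w,w)$. For a prime $\fp$ of norm $q$, put
$$\alpha_\fp(t)=\lim_{e\to\infty}q^e\,\mathrm{Prob}\big\{(w,w)\equiv t\bmod\fp^e\big\},$$
where $w$ is uniformly distributed in the completion $\Lambda'_\fp$.

\begin{thm}[Siegel, Weil]\label{siegel}
Let $\Gamma_U$ be an arithmetic subgroup of $\Spin(U)$ that preserves $\Lambda'$. The mean, over $g\in\Gamma_U\backslash\prod_\sigma\Spin(U_\sigma)$, of the number of nonzero $w\in\Lambda'\cap gB$ with $(w,w)=t$ is
$$\frac{D^{1/2}}{\covol\Lambda}\prod_\sigma\delta_\sigma(t)\prod_\fp\alpha_\fp(t).$$
\end{thm}

This is \cite[Th\'eor\`eme 5]{We}, applied to the invariant probability measure on the adelic quotient of the spin group; see also \cite{Kn}. Strong approximation identifies the adelic mean with the one above. The first factor converts Tamagawa measures on $U$ and on $k$ to the measures used here. The value $t=0$ is allowed, and it contributes only when $d=1$.

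We apply the theorem with $U=v^\perp$ and $\Lambda=L\cap U$, where $v$ is a root of norm $m$.

\begin{lemma}\label{local}
For every coset $\Lambda'$ of $\Lambda$ and every $t\in k$,
$$\prod_\fp\alpha_\fp(t)\leq4^d\Nm\fs,\qquad\text{and moreover}\qquad \covol\Lambda\geq\frac{P^{N/2}\,Y^{d/2}}{D^{1/2}\Nm\fs}.$$
\end{lemma}

\begin{proof}
Fix $\fp$. Let $\psi$ be an additive character of $k_\fp$ with conductor $\OO_\fp$, give $\OO_\fp$ measure $1$, and let $G(a)$ be the mean of $\psi(a(w,w))$ over $w\in\Lambda'_\fp$. Fourier inversion gives $\alpha_\fp(t)\leq\int_{k_\fp}|G(a)|\,da$. Expanding $|G(a)|^2$ and averaging over one of the two variables shows that
$$|G(a)|^2\leq\mathrm{Prob}\{y\in\Lambda_\fp\mid 2a(y,\Lambda_\fp)\subset\OO_\fp\}.$$

Divide the form by a generator of $\fs_\fp$ and reduce modulo $\fp$. On $L_\fp$ the result has rank at least $N/2$. Since $\Lambda_\fp$ is a direct summand of corank one, on $\Lambda_\fp$ it has rank at least $N/2-2\geq6$. So if $2a\fs_\fp=\fp^{-j}$ with $j\geq1$, then $|G(a)|\leq q^{-3j}$. Let $\ell$ be the valuation of $2\fs$ at $\fp$. The set of $a$ with $2a\fs_\fp\subset\fp^{-j}$ has measure $q^{\ell+j}$, and hence
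$$\alpha_\fp(t)\leq q^\ell\sum_{j\geq0}q^{-2j}.$$
The product over $\fp$ is at most $\Nm(2\fs)\zeta_k(2)\leq(2\zeta(2))^d\Nm\fs\leq4^d\Nm\fs$.

The volume ideal of $L$ is contained in $\fs^N$, so $\covol L\geq P^{N/2}$. The orthogonal projection of $L$ to $kv$ is $\fs m^{-1}v$, which has covolume $D^{1/2}\Nm\fs\,(\Nm m)^{-1/2}$. The covolume of $\Lambda$ is the quotient of these two numbers, and $\Nm m\geq Y^d$.
\end{proof}

\subsection{The distance estimate}\label{estimate}
For $x\in H_v$, let $\nu(x)$ be the number of roots $w\notin kv$ with $\dist(x,H_w)\leq4$. We show that the mean of $\nu$ over $\Gamma_{H_v}\backslash H_v$ is at most $1/2$. As $\nu$ takes non-negative integer values, this gives Proposition~\ref{sparse}(iii).

Let $w$ be one of the roots counted, and put
$$m'=(w,w)\in\cM,\qquad b=(w,v)\in\fs,\qquad w'=w-\frac bm\,v .$$
Then $w'$ is a nonzero vector of $U$ with norm $t=m'-b^2/m$. It lies in a coset of $\Lambda$ which depends only on $b$.

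At the place $\sigma_1$ we have $|(w,x)|\leq\sqrt{2Y}\sinh4$. The projection of $w$ to the positive definite space $x^\perp$ has squared length $m'+(w,x)^2$, so its length is at most
$$\rho=\sqrt{2Y}\cosh4.$$
At the other places $w$ has length at most $\sqrt{2Y}$. Since $v\in x^\perp$, it follows that $|\sigma b|\leq2Y\cosh4$ for all $\sigma$. By Lemma~\ref{count} and \eqref{defY}, the number of pairs $(m',b)$ that can occur, for any $x$, is at most
\begin{equation}\label{pairs}
\big(C_3^d(\varepsilon N)^dD^{1/2}\big)^2=(C_3\varepsilon N)^{2d}D .
\end{equation}

It also follows that $w'\in B_x=\prod_\sigma B_{x,\sigma}$. Here $B_{x,\sigma}$ is the ball of radius $\rho$ in $U_\sigma$ for $\sigma\neq\sigma_1$, and
$$B_{x,\sigma_1}=\{ax+y\mid y\in U_{\sigma_1},\ y\perp x,\ |a|\leq\rho,\ |y|\leq\rho\}.$$
These sets satisfy $B_{gx}=gB_x$, so Theorem~\ref{siegel} applies to them.

Let $\omega_j\leq(2\pi e/j)^{j/2}$ be the volume of the unit ball in $\R^j$. On the ball of radius $\rho$ in $\R^j$, the density of $|y|^2$ is at most $\frac j2\omega_j\rho^{j-2}$. Use this with $j=N-1$ at the definite places. At $\sigma_1$, use it with $j=N-2$ and integrate over $a$. In both cases we get
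$$\delta_\sigma(t)\leq N\max(\omega_{N-1},\omega_{N-2})\,\rho^{N-3}\leq(C_2Y/N)^{(N-3)/2}.$$
By Theorem~\ref{siegel} and Lemma~\ref{local}, the mean contribution of one pair $(m',b)$ to $\nu$ is at most
$$D^{1/2}\cdot\frac{D^{1/2}\Nm\fs}{P^{N/2}Y^{d/2}}\cdot\Big(\frac{C_2Y}{N}\Big)^{d(N-3)/2}\cdot4^d\Nm\fs
=\frac{4^d\,(C_2\varepsilon)^{d(N-3)/2}}{(\varepsilon N)^{d/2}\,D}.$$
On multiplying by \eqref{pairs} the discriminant cancels. Take $\varepsilon=\min(1,1/4C_2)$. The mean of $\nu$ is then at most
$$\big(4C_3^2\,N^{3/2}\,2^{3-N}\big)^d,$$
which is at most $1/2$ as soon as $N$ exceeds an absolute constant. Together with \eqref{rbound}, this completes the proof of Proposition~\ref{sparse}.\qed

\section{Crossing cocycles and thin subgroups}\label{cross}

\subsection{Collars}\label{collars}
Let $\Gamma$ be rational, and let $\cH_1,\dots,\cH_r$ be as in Proposition~\ref{sparse}. Choose a torsion-free subgroup $\Gamma_1$ of finite index in $\Gamma$. If $\Gamma$ is congruence, take for $\Gamma_1$ a principal congruence subgroup. In the manifold $M=\Gamma_1\backslash\HH^n$, the orbit $\cH_j$ gives an immersed hypersurface $Z_j$, possibly disconnected, of finite volume $z_j>0$.

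Call a point of $H\in\cH$ \emph{isolated} if it is at distance more than $4$ from all other members of $\cH$. The isolated points of $Z_j$ have volume at least $z_j/2$. Let $x\in H$ be isolated, and let $x(t)$, $|t|\leq2$, be the geodesic through $x$ normal to $H$. Every other member of $\cH$ is at distance more than $2$ from $x(t)$. So $H$ is the unique member of $\cH$ closest to $x(t)$, and $x$ is the closest point on it. Consequently these normal segments are embedded and pairwise disjoint in $M$. On their union the volume element is
\begin{equation}\label{volume}
\cosh^{n-1}t\,\,dt\,dx .
\end{equation}

\subsection{Cocompact lattices}
Let $a=(a_1,\dots,a_r)\in\R^r$, and put $a_H=a_j$ for $H\in\cH_j$. For points $x,y\in\HH^n$ lying on no member of $\cH$, define
$$c_a(x,y)=\sum_{H\text{ separates }x\text{ from }y}a_H\,e_H\ \in E,$$
where $e_H$ is the unit vector orthogonal to $H$ with $(e_H,y)>0$. Then $c_a(x,y)+c_a(y,z)=c_a(x,z)$ and $c_a(\gamma x,\gamma y)=\gamma c_a(x,y)$ for $\gamma\in\Gamma$. So, for a fixed base point $o$, the map $\gamma\mapsto c_a(o,\gamma o)$ is a cocycle of $\Gamma$ with values in $E$.

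\begin{prop}\label{real}
If $\Gamma$ is cocompact and $n$ exceeds an absolute constant, then this cocycle is a coboundary only for $a=0$.
\end{prop}

\begin{proof}
Suppose that $c_a(o,\gamma o)=\gamma u-u$ for some $u\in E$ and all $\gamma\in\Gamma$. Then $F(x)=u+c_a(o,x)$ is constant on chambers and satisfies $F(\gamma x)=\gamma F(x)$. The function $f(x)=(F(x),x)$ is therefore $\Gamma$-invariant. Across $H$ it changes by $a_H(e_H,x)$, which vanishes on $H$. So $f$ is continuous, and near any point it has the form
\begin{equation}\label{localform}
f(x)=(u',x)+\sum_H\tfrac12a_H\,|(e_H,x)|
\end{equation}
with $u'\in E$ and a finite sum. We estimate the $L^1$ norm of $f$ on $M$ in two ways.

A linear function $\ell$ on $E$ satisfies $\ell''=\ell$ along unit speed geodesics of $\HH^n$. Hence $\Delta\ell=n\ell$, where $\Delta=\mathrm{div}\,\mathrm{grad}$. Also $(e_H,x)$ is the hyperbolic sine of the signed distance to $H$. So \eqref{localform} gives
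$$(\Delta-n)f=\sum_ja_j\,\delta_{Z_j}$$
as distributions on $M$, where $\delta_{Z_j}$ is the volume measure of $Z_j$. On a closed manifold the resolvent $(n-\Delta)^{-1}$ has a positive kernel of integral $1/n$. Therefore
\begin{equation}\label{upper}
\int_M|f|\leq\frac1n\sum_j|a_j|z_j .
\end{equation}

On the other hand, let $x$ be an isolated point of $Z_j$. Its normal segment meets no other hyperplane, so \eqref{localform} gives
$$f(x(t))+f(x(-t))=2f(x)\cosh t+a_j\sinh t\qquad(0\leq t\leq2).$$
Since $\cosh$ and $\sinh$ are linearly independent, the absolute constant
$$\kappa=\min_{s\in\R}\int_1^2|s\cosh t+\sinh t|\,dt$$
is positive. Integrating over the parts $1\leq|t|\leq2$ of the normal segments, and using \eqref{volume}, we find
$$\int_M|f|\geq\frac\kappa2\,(\cosh1)^{n-1}\sum_j|a_j|z_j .$$
For large $n$ this contradicts \eqref{upper} unless $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
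Let $\Gamma$ be rational. Proposition~\ref{real} gives
$$\dim H^1(\Gamma,E)\geq r\geq(c_0n)^dD^{1/2}.$$
A cocycle is determined by its values on generators, so $\dim H^1(\Gamma,E)\leq N\rk\Gamma$. We may assume that $c_0\leq1$. Since $d\geq2$, part (i) follows with $c=c_0^2/2$. The assertion about even $n$ is in Lemma~\ref{rational}.

In general, let $g=\rk\Gamma$. By Lemma~\ref{rational}, the rational lattice $\Gamma_0$ has index at most $2^g$ in $\Gamma$. Schreier's bound gives $\rk\Gamma_0\leq2^gg\leq4^g$, and (ii) follows by applying (i) to $\Gamma_0$.
\end{proof}

\subsection{Congruence lattices}
Let $\chi_j(\gamma)\in\Z/2$ be the parity of the number of members of $\cH_j$ that separate $o$ from $\gamma o$. This is a homomorphism $\Gamma\to\Z/2$, and it does not depend on the base point $o$.

Its values on the two kinds of involution studied in \cite{FMS} are easily found. The mirror of a reflection $\gamma\in\Gamma$ is not in $\cH$, by Proposition~\ref{sparse}(ii). Taking $o$ near a generic point of that mirror, we see that $\chi_j(\gamma)=0$. Thus $\chi_j$ factors through Vinberg's quotient $\Gamma/R(\Gamma)$. If $\gamma$ is the Cartan involution at a point $p$, then taking $o$ near $p$ shows that $\chi_j(\gamma)$ counts, modulo $2$, the members of $\cH_j$ through $p$.

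We use the theorem of Burger and Sarnak \cite[Corollary 1.3]{BuS}: if $\Gamma_1$ is a congruence subgroup of simplest type and $n\geq3$, then the spectrum of $-\Delta$ on the functions of mean zero on $M$ lies in $[(2n-3)/4,\infty)$.

\begin{prop}\label{modtwo}
If $\Gamma$ is congruence and $n$ exceeds an absolute constant, then $\chi_1,\dots,\chi_r$ are linearly independent over $\F_2$.
\end{prop}

\begin{proof}
Suppose that $\sum_{j\in J}\chi_j=0$ for a non-empty set $J$. Let $\cH_J$ be the union of the $\cH_j$ with $j\in J$, and let $z=\sum_{j\in J}z_j$. Put $s(x)=1$ or $s(x)=-1$ according as an even or an odd number of members of $\cH_J$ separate $x$ from $o$. By assumption $s$ is $\Gamma$-invariant. So
$$h(x)=s(x)\min\Big(1,\ \min_{H\in\cH_J}\dist(x,H)\Big)$$
is a bounded $1$-Lipschitz function on $M$. Its gradient vanishes outside the $1$-neighbourhood of $\bigcup_{j\in J}Z_j$, and hence
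$$\int_M|\nabla h|^2\leq2z\,(\cosh1)^{n-1}.$$

Consider the normal segment through an isolated point of some $Z_j$ with $j\in J$. The function $h$ equals $1$ on one of its two pieces $3/2\leq|t|\leq2$, and $-1$ on the other. By \eqref{volume}, each of the sets $\{h=1\}$ and $\{h=-1\}$ has volume at least $\frac z4(\cosh\frac32)^{n-1}$. The mean $\bar h$ of $h$ differs by at least $1$ from one of the values $\pm1$. Therefore
$$\frac{\int_M|\nabla h|^2}{\int_M|h-\bar h|^2}\leq8\Big(\frac{\cosh1}{\cosh(3/2)}\Big)^{n-1}.$$
For large $n$ the right side is less than $(2n-3)/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
If $\Gamma$ is rational, then $(\chi_1,\dots,\chi_r)$ maps $\Gamma/R(\Gamma)$ onto $(\Z/2)^r$ by Proposition~\ref{modtwo}. This is (i).

In general, put $g=\dim H^1(\Gamma,\F_2)$. The pro-$2$ completion of $\Gamma$ has $g$ generators. By Lemma~\ref{rational}, $\Gamma_0$ is a normal subgroup whose index is a power of $2$ and at most $2^g$. Its pro-$2$ completion is therefore an open subgroup, of the same index, in that of $\Gamma$. Schreier's bound gives $\dim H^1(\Gamma_0,\F_2)\leq2^gg\leq4^g$. As $\Gamma_0$ is rational and congruence, (ii) follows from (i).
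\end{proof}

\end{document}
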